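# Entropy contraction for the systematic-scan Gibbs sampler: Optimal mixing in every update order

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Gibbs sampler is usually run with a fixed update order, whereas its sharp mixing bounds mostly concern randomly chosen coordinates. For basic non-monotone models, such as the hard-core model up to the uniqueness threshold, optimal mixing in an arbitrary fixed order has been an open problem.

We treat a sweep as one pass of cyclic projections in relative entropy and show that this single pass is a contraction. This gives mixing in $O(\log n)$ sweeps, in every order, for the hard-core and Ising models in the uniqueness regime on graphs of arbitrary degree. The same holds for spectrally independent systems of bounded degree and for the Sherrington–Kirkpatrick model with $\beta<1/4$. For smooth, strongly log-concave targets we determine the worst-case contraction rate up to a constant factor when the condition number exceeds the number of blocks.

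## 1 Introduction

### Motivation

The Gibbs sampler draws from a distribution $\pi$ on $n$ coordinates by repeatedly resampling one coordinate given the others. The *random scan* picks this coordinate uniformly. The *systematic scan* visits all coordinates in a fixed order, and one such pass is called a *sweep*. The two versions can differ in speed by polynomial factors [1], so results for one do not transfer automatically to the other.

For the random scan, $O(n\log n)$ updates suffice for spectrally independent systems of bounded degree [2, 3, 4]. They also suffice for the hard-core and Ising models in the uniqueness regime at any degree [5, 6], and for high-temperature spin glasses [7]. For log-concave targets, Ascolani, Lavenant and Zanella [8] proved a sharp entropy contraction.

The matching bound of $O(\log n)$ sweeps is known in much narrower settings. It holds under Dobrushin-type conditions [9, 10] and for the even/odd order on bipartite graphs [11, 12]. Blanca and Zhang [12] obtained it for every order under spectral independence and bounded degree, but only for monotone systems.

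General comparison theorems [13, 14] concern the spectral gap. The resulting mixing bounds carry the factor $\log(1/\pi_{\min})$, which is at least of order $n$ in the models above. For continuous targets, conductance bounds are given in [15].

We ask whether the systematic scan contracts entropy and mixes optimally, in every order, in the regimes where the random scan does.

### Mathematical background and projective formulation of the scan

Let $P_j$ be the Markov kernel that resamples coordinate $j$, and let $H(\mu|\nu)$ denote relative entropy. Then $\mu P_j$ is the projection of $\mu$, with respect to $H$, onto $S_j=\{\nu:\nu P_j=\nu\}$. A sweep
$$P=P_1P_2\cdots P_n$$
is therefore one pass of cyclic projections towards $\pi\in\bigcap_jS_j$. The $L^2$ form of this observation is classical [16, 13].

Our starting point is an estimate of Plunder and Merino-Aceituno [17], proved for position-based dynamics. They show that a single pass of Euclidean projections onto prox-regular sets already reduces the error by a fixed factor. Their argument has three parts.

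1. A Pythagorean inequality shows that each projection lowers the squared error by about its squared step length.
2. The triangle inequality bounds the distance to each individual set by the step lengths.
3. *Metric calmness* bounds the distance to the intersection by the distances to the individual sets.

For the Gibbs sampler, the first part is the chain rule for entropy. The third is approximate tensorization of entropy [18], the inequality behind many random-scan results. The second part is the obstacle. Relative entropy has no triangle inequality, and even in a Hilbert space this step loses a factor that grows with $n$.

### Main results

We prove four substitutes for the triangle inequality. Each yields (Theorem 3.6)
$$H(\mu P|\pi)\le\frac{K}{K+1}\,H(\mu|\pi)\qquad\text{for all }\mu\text{ and every update order},\tag{1}$$
with an explicit $K$. The consequences are as follows.

- For spectrally independent, marginally bounded systems of bounded degree, $K$ is independent of $n$. Monotonicity is not needed. This covers $q$-colorings for $q\ge 11\Delta/6$, where Dobrushin's condition requires $q>2\Delta$.
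- For the hard-core model, and for Ising models of either sign, $K$ depends only on the gap to the uniqueness threshold. In particular it is independent of the degree.
- For the Sherrington–Kirkpatrick model with $\beta<1/4$, with high probability, $K$ depends only on $\beta$, simultaneously for all $n!$ orders.
- For log-concave targets with condition number $\kappa$ and $n$ blocks, $K=(n-1)\kappa$. This is optimal up to an absolute constant when $\kappa\ge n+1$.

The first three statements give mixing in $O(\log n)$ sweeps.

The bounded-degree estimate adapts the proof of the detectability lemma in [19] to the Hellinger distance. The degree-free estimate is an entropic counterpart of the strengthened Cauchy–Schwarz argument for subspace corrections [20], and is related to the sweeping-out method of [21]. The log-concave estimate parallels the analysis of cyclic coordinate descent in [22]. To our knowledge the four conclusions are new, although very recent preprints may overlap with them, most plausibly in the bounded-degree case.

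### Structure of the article

Section 2 collects the notation, the cited results and the assumptions. Section 3 contains the projection estimates and the proof of (1). Section 4 treats the models and shows sharpness. Appendices A and B verify the calmness assumptions for the Ising and hard-core models.

## 2 Preliminaries

Let $V=\{1,\dots,n\}$ with $n\ge2$, and let $\pi$ be a probability measure on a product $\Omega=\prod_{j\in V}\Omega_j$ of standard Borel spaces. The letter $\mu$ denotes a probability measure with $H(\mu|\pi)<\infty$. If $\Omega$ is finite, $\pi_{\min}$ is the smallest positive value of $\pi$.

For $A\subseteq V$, let $P_A$ resample $x_A$ from $\pi(\cdot\,|x_{V\setminus A})$, and set
$$D_A(\mu):=H(\mu|\mu P_A).$$
This is the $\mu$-average of the relative entropy between the conditional laws of $x_A$ under $\mu$ and under $\pi$. We write $D_j$ and $D_{jk}$ for sets of one and two sites, and $D^\nu_A$ if the reference measure is $\nu$. Note that $D_V(\mu)=H(\mu|\pi)$.

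The chain rule gives the Pythagorean identity
$$D_A(\mu)=D_B(\mu)+D_A(\mu P_B)\qquad\text{for }B\subseteq A.\tag{2}$$
In particular $D_B\le D_A$. We also use two standard facts.

- If $\pi$ is a product over a partition $A_1,\dots,A_r$ of $V$, then $D_V\le\sum_iD_{A_i}$.
- A linear inequality between the $D_B$, $B\subseteq A$, holds for $\pi$ if it holds for every conditional law of $x_A$. This follows by averaging.

Finally, we recall the variational inequality $\mathbb E_\mu\varphi\le H(\mu|\nu)+\log\mathbb E_\nu e^\varphi$. For a random vector $s$, optimizing over $\varphi=w\cdot s$ gives
$$\log\mathbb E_\nu e^{w\cdot s}\le\tfrac{\sigma}{2}|w|^2\ \text{ for all }w\quad\Longrightarrow\quad|\mathbb E_\mu s|^2\le2\sigma H(\mu|\nu).\tag{3}$$

**Lemma 2.1 (Conditioning on an observation).** *Let $Z$ be generated from $X$ by a fixed Markov kernel. Let $\mu^Z$ and $\pi^Z$ be the conditional laws of $X$ given $Z$ when $X\sim\mu$ and $X\sim\pi$, respectively. Then $\mathbb E_\mu D_A^{\pi^Z}(\mu^Z)\le D_A(\mu)$.*

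*Proof.* The kernel is the same under both laws. Hence $D_A(\mu)$ equals the conditional relative entropy of $(X_A,Z)$ given $X_{V\setminus A}$. By the chain rule, this is at least the conditional relative entropy of $X_A$ given $(X_{V\setminus A},Z)$, which is the left-hand side. ∎

### 2.1 Known results for spin systems

The *hard-core model* with fugacity $\lambda>0$ gives weight $\lambda^{|x|}$ to each independent set $x$ of a graph. For maximum degree $\Delta\ge3$, its uniqueness threshold satisfies
$$\lambda_c(\Delta)=\frac{(\Delta-1)^{\Delta-1}}{(\Delta-2)^\Delta}\le\frac4{\Delta-2}.$$
The *Ising model* is $\pi_{J,h}(x)\propto\exp(\frac12x^\top Jx+h\cdot x)$ on $\{-1,1\}^n$, with $J$ symmetric. The diagonal of $J$ does not affect it.

**Theorem 2.2.** *The following results are known.*

1. *[2] Consider a Gibbs distribution on a graph of maximum degree at most $\Delta$. Suppose that, under every pinning, its support is connected by single-site changes, its positive one-site marginals are at least $b$, and it is $\eta$-spectrally independent. Then $D_V\le C\sum_jD_j$ with $C=C(\Delta,b,\eta)$. By [3, 4], the same inequality holds with $C=C(\Delta,q)$ for uniform proper $q$-colorings with $\Delta\ge3$ and $q\ge11\Delta/6$.*
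2. *[5], see also [6]. Let $\delta,\theta\in(0,1)$, and let $\pi$ be a hard-core model with $\lambda\le(1-\delta)\lambda_c(\Delta)$. Let $Z$ retain each vertex of $X$ independently with probability $1-\theta$. Then $H(\mu|\pi)\le C_{\delta,\theta}\,\mathbb E_\mu H(\mu^Z|\pi^Z)$, where $C_{\delta,\theta}$ depends only on $\delta$ and $\theta$. In [5] this is called magnetized block factorization.*
3. *[23, 24] Let $J$ be $\beta$ times the adjacency matrix of a graph of maximum degree $\Delta\ge3$, with $(\Delta-1)\tanh|\beta|\le1-\delta$. For every $h$, the covariance matrix of $\pi_{J,h}$ has norm at most $1+\sum_{\ell\ge1}\Delta(\Delta-1)^{\ell-1}\tanh^\ell|\beta|\le3/\delta$.*
4. *[25] If the spectrum of $J$ lies in an interval of length $1-\delta$, then for every $h$ the covariance matrix of $\pi_{J,h}$ has norm at most $1/\delta$.*

### 2.2 Assumptions

Different parts of the main theorem use different assumptions from this list.

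- **(H1) Metric calmness.** $H(\mu|\pi)\le C\sum_jD_j(\mu)$ for all $\mu$.
- **(H2) Bounded degree.** $\Omega$ is finite, and $\pi(x_j|x_{V\setminus\{j\}})\ge b$ whenever $\pi(x)>0$. There is a graph on $V$ of maximum degree $\Delta$ such that any two non-adjacent coordinates are independent given all the others.
- **(H3) Calmness of pairs.** There are $\rho_{jk}=\rho_{kj}\in[0,1)$ such that
$$(1-\rho_{jk})D_{jk}\le D_j+D_k\quad(j\ne k),\qquad\max_j\sum_{k\ne j}\log\frac1{1-\rho_{jk}}\le a.$$
- **(H4) Calmness of blocks.** There are $c_\ell\ge1$, for integers $0\le\ell<\log_2n$, such that $D_{A\cup B}\le c_\ell(D_A+D_B)$ for all disjoint $A,B$ with $|A|,|B|\le2^\ell$.
- **(H5) Log-concavity.** $\Omega_j=\mathbb R^{N_j}$ and $\pi\propto e^{-U}$, where $U\in C^2$ and $0\prec\alpha I\preceq\nabla^2U\preceq LI$. We put $\kappa=L/\alpha$.

All five assumptions are invariant under relabeling the coordinates. It therefore suffices to study the order $1,\dots,n$.

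### 2.3 From one sweep to mixing times

We denote the iterates and the step sizes of a sweep by
$$\mu_0:=\mu,\qquad\mu_k:=\mu_{k-1}P_k,\qquad v_k:=D_k(\mu_{k-1}).$$
By (2),
$$D_k(\mu_k)=0\qquad\text{and}\qquad H(\mu|\pi)-H(\mu P|\pi)=\sum_{k=1}^nv_k.\tag{4}$$

**Definition 2.3 (Stability).** The scan is *$K$-stable* if $H(\mu P|\pi)\le K\sum_kv_k$ for all $\mu$.

**Proposition 2.4.** *$K$-stability is equivalent to (1). If it holds and $\Omega$ is finite, then from every state in the support of $\pi$ the scan is within total variation distance $\varepsilon$ of $\pi$ after*
$$t\ge(K+1)\log\frac{\log(1/\pi_{\min})}{2\varepsilon^2}$$
*sweeps.*

*Proof.* The equivalence follows from (4). Iterating (1) gives $H(\delta_xP^t|\pi)\le e^{-t/(K+1)}\log(1/\pi_{\min})$. Pinsker's inequality concludes the proof. ∎

## 3 Convergence of the systematic scan

The aim is to bound the error at the end of a sweep by the steps taken during it.

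### 3.1 Estimates for projection errors

For sparse systems we can pass to a true metric and skip the projections that commute.

**Lemma 3.1 (Basic error bound).** *Under (H2),*
$$\sum_jD_j(\mu_n)\le4\Delta^2\Big(2+\log\frac1b\Big)\sum_kv_k.$$

*Proof.* Let $d(\mu,\nu)^2=\sum_x(\sqrt{\mu(x)}-\sqrt{\nu(x)})^2$. The Hellinger metric $d$ does not increase under Markov kernels, and $d^2\le H$. Put $d_j(\mu)=d(\mu,\mu P_j)$.

If $k\neq j$ is not adjacent to $j$, then $P_jP_k=P_kP_j$. Hence
$$d_j(\mu P_k)=d(\mu P_k,\mu P_jP_k)\le d_j(\mu).$$
If $k$ is adjacent to $j$, the triangle inequality through $\mu$ and $\mu P_j$ gives $d_j(\mu P_k)\le d_j(\mu)+2d(\mu,\mu P_k)$. Since $d_j(\mu_j)=0$, we obtain
$$d_j(\mu_n)\le2\sum_{k\sim j}\sqrt{v_k},\qquad\text{and so}\qquad\sum_jd_j(\mu_n)^2\le4\Delta^2\sum_kv_k.$$

To return to entropy, we use
$$t\log t-t+1\le(2+\log_+t)(\sqrt t-1)^2\qquad(t\ge0).$$
With $t=s^2$, the right side minus the left side vanishes at $s=1$. For $s\le1$ its derivative is $4(s-1-s\log s)\le0$. For $s\ge1$ it equals $3s^2-4s+1-4s\log s+2\log s$, which is convex with zero derivative at $1$. This proves the inequality.

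The density of $\mu_n$ with respect to $\mu_nP_j$ is at most $1/b$. Therefore $D_j(\mu_n)\le(2+\log\frac1b)\,d_j(\mu_n)^2$, and the claim follows. ∎

The next estimate charges each neighbor according to the strength of its interaction. It needs neither a metric nor a lower bound on the marginals.

**Lemma 3.2 (Single projection error).** *Under (H3), for $j\ne k$,*
$$D_j(\mu P_k)\le\frac{D_j(\mu)+\rho_{jk}D_k(\mu)}{1-\rho_{jk}}.$$

*Proof.* By (2) and (H3),
$$D_j(\mu P_k)\le D_{jk}(\mu P_k)=D_{jk}(\mu)-D_k(\mu)\le\frac{D_j(\mu)+D_k(\mu)}{1-\rho_{jk}}-D_k(\mu).\qquad∎$$

**Theorem 3.3 (Iterated projection error).** *Assume (H3). If $0\le l\le m\le n$ and $j\notin\{l+1,\dots,m\}$, then*
$$D_j(\mu_m)\le e^a\Big(D_j(\mu_l)+\sum_{k=l+1}^m\rho_{jk}v_k\Big).\tag{5}$$
*In particular,*
$$\sum_jD_j(\mu_n)\le ae^a\sum_kv_k.\tag{6}$$

*Proof.* Apply Lemma 3.2 for $k=l+1,\dots,m$. Every product of factors $(1-\rho_{jk})^{-1}$ that appears is at most $e^a$, which gives (5). For (6), take $l=j$ and $m=n$, and use $D_j(\mu_j)=0$. Then sum over $j$, using $\sum_{j\ne k}\rho_{jk}\le a$. ∎

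In a spin glass the interactions are not absolutely summable, and $a$ grows with $n$. To retain the cancellations between them, we bisect the sweep.

**Lemma 3.4 (Block projection error).** *Under (H4), $H(\mu|\pi)\le\big(\prod_\ell c_\ell\big)\sum_kv_k$.*

*Proof.* For an interval $I\subseteq V$, let $v(I)$ be the sum of the step sizes when $I$ is swept starting from $\mu$. Put $K_\ell=c_0\cdots c_{\ell-1}$. We show by induction on $\ell$ that
$$D_I(\mu)\le K_\ell\,v(I)\qquad\text{for all }\mu\text{ and all intervals with }|I|\le2^\ell.$$
For $\ell=0$ this is an equality.

Let $|I|\le2^{\ell+1}$. Split $I$ into consecutive intervals $I_1,I_2$ of size at most $2^\ell$. Let $\mu'$ be the law after sweeping $I_1$, and let $w_1,w_2$ be the sums of the step sizes in the two parts. By (2) and the induction hypothesis,
$$D_I(\mu)=w_1+D_I(\mu'),\qquad D_{I_1}(\mu')=D_{I_1}(\mu)-w_1\le(K_\ell-1)w_1,\qquad D_{I_2}(\mu')\le K_\ell w_2.$$
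Applying (H4) to $\mu'$ and using $c_\ell\ge1$, we get
$$D_I(\mu)\le w_1+c_\ell\big((K_\ell-1)w_1+K_\ell w_2\big)\le K_{\ell+1}(w_1+w_2).$$
The choice $I=V$ proves the lemma. ∎

For continuous targets we measure the remaining error by the Fisher information.

**Lemma 3.5 (Error in Fisher information).** *Assume (H5), and let $f=d\mu/d\pi$ be bounded. Then $g=d(\mu P)/d\pi$ is positive and locally Lipschitz, and*
$$\int|\nabla\log g|^2g\,d\pi\le2(n-1)L\sum_kv_k.$$

*Proof.* Each $P_k$ is reversible. Hence $g(y)=\int f(x)R(y,x)\,dx$, where
$$R(y,x)=\prod_{k=1}^n\pi(x_k\,|\,y_{<k},x_{>k})$$
is the transition density of the reversed sweep. The logarithm of the $k$-th factor is
$$-U(y_{<k},x_{\ge k})-\log\int e^{-U(y_{<k},z,x_{>k})}\,dz.$$
For $k=1$ it does not depend on $y$. For $k\ge2$, the first term has Hessian at least $-LI$ in $y$. The second term, including its sign, is convex by Prékopa's theorem. Both are differentiable.

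With $\sigma=(n-1)L$ and $s(y,x)=\nabla_y\log R(y,x)$, it follows that
$$R(y+w,x)\ge R(y,x)\exp\big(w\cdot s(y,x)-\tfrac\sigma2|w|^2\big)\qquad\text{for all }w.\tag{7}$$
Let $R_y=R(y,x)\,dx$ and $Q_y=fR_y/g(y)$. Integrating (7) over $x$ gives $\log\mathbb E_{R_y}e^{w\cdot s}\le\frac\sigma2|w|^2$. By (3),
$$|\mathbb E_{Q_y}s|^2\le2\sigma H(Q_y|R_y).$$

Next, multiply (7) by $f(x)$, integrate, and apply Jensen's inequality. This yields
$$\log g(y+w)\ge\log g(y)+w\cdot\mathbb E_{Q_y}s-\tfrac\sigma2|w|^2.$$
Thus $\log g+\frac\sigma2|\cdot|^2$ is a finite convex function, and $\nabla\log g(y)=\mathbb E_{Q_y}s$ almost everywhere. Finally, since $R$ preserves $\pi$,
$$\int H(Q_y|R_y)\,g(y)\,\pi(dy)=\int f\log f\,d\pi-\int g\log g\,d\pi=\sum_kv_k.\qquad∎$$

### 3.2 Proof of stability and convergence

**Theorem 3.6 (Convergence of the systematic scan).** *For every update order, the contraction (1) holds with*

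- *(a) $K=4C\Delta^2(2+\log\frac1b)$ under (H1) and (H2);*
- *(b) $K=Cae^a$ under (H1) and (H3);*
- *(c) $K=\prod_\ell c_\ell-1$ under (H4);*
- *(d) $K=(n-1)\kappa$ under (H5).*

*Proof.* By Proposition 2.4 it suffices to prove $K$-stability.

**Step 1.** Apply (H1) to $\mu_n=\mu P$. Lemma 3.1 then gives (a), and (6) gives (b).

**Step 2.** Subtracting $\sum_kv_k$ in Lemma 3.4 and using (4) gives (c).

**Step 3.** Under (H5), the Bakry–Émery logarithmic Sobolev inequality states that
$$H(\mu P|\pi)\le\frac1{2\alpha}\int|\nabla\log g|^2g\,d\pi.$$
Together with Lemma 3.5, this proves (d) for bounded $f$.

For general $f$, let $\mu^{(r)}$ have density proportional to $\min(f,r)$. As $r\to\infty$, we have $H(\mu^{(r)}|\pi)\to H(\mu|\pi)$, and $\mu^{(r)}P\to\mu P$ in total variation. Lower semicontinuity of $H$ extends (1) to $\mu$. ∎

## 4 Applications and sharpness

All statements in this section hold for every update order. By Proposition 2.4, a constant $K$ gives mixing in $O(\log n)$ sweeps whenever $\log(1/\pi_{\min})$ is polynomial in $n$.

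### 4.1 Systems of bounded degree

**Corollary 4.1.** *For the systems in Theorem 2.2(1), including $q$-colorings with $q\ge11\Delta/6$, inequality (1) holds with $K$ independent of $n$. The scan mixes in $O(\log n)$ sweeps.*

*Proof.* Theorem 2.2(1) gives (H1). Assumption (H2) holds, with $b=1/q$ for colorings, and $\pi_{\min}\ge b^n$. Apply Theorem 3.6(a). ∎

### 4.2 Hard-core and Ising models of arbitrary degree

**Corollary 4.2.** *Let $\delta\in(0,1)$, and consider a graph of maximum degree $\Delta\ge3$. Inequality (1) holds with $K$ depending only on $\delta$ for*

- *(i) the hard-core model with $\lambda\le(1-\delta)\lambda_c(\Delta)$;*
- *(ii) the Ising model with coupling $\beta$ of either sign, $(\Delta-1)\tanh|\beta|\le1-\delta$, and arbitrary fields.*

*The scan mixes in $O_\delta(\log n)$ sweeps if $\lambda\ge e^{-n}$ in (i), and if $\|h\|_\infty\le n$ in (ii).*

*Proof.* We verify the assumptions of Theorem 3.6(b).

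(i) Lemma B.2 gives (H3) with $a=\Delta\lambda\le12$. Proposition B.3 gives (H1).

(ii) We have $\|J\|\le\Delta|\beta|\le\frac\Delta2\log\frac\Delta{\Delta-2}<2$. Apply Lemma A.1 to the partition into single sites, with $\chi=3/\delta$ from Theorem 2.2(3). This gives (H1) with $C=e^{12/\delta}$.

The conditional law of two spins is an Ising model, and every covariance matrix of two spins has norm at most $2$. Lemma A.1 with $\chi=2$ therefore gives (H3) with $(1-\rho_{jk})^{-1}=e^{4|J_{jk}|}$. Hence we may take $a=8$. ∎

**Remark 4.3.** The order $\log n$ cannot be improved. For the hard-core model on a single edge, each sweep multiplies the bias of the second site by $p^2$, where $p=\lambda/(1+\lambda)$. On a graph with order $n$ isolated edges, the number of occupied second sites reveals this bias as long as $p^{2t}\gg n^{-1/2}$.

### 4.3 The Sherrington–Kirkpatrick model

Let $J_{jk}=\beta G_{jk}/\sqrt n$ for $j\ne k$ and $J_{jj}=0$, where $G$ is symmetric with independent standard Gaussian entries above the diagonal. Here $\sum_k|J_{jk}|$ is of order $\sqrt n$.

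**Corollary 4.4.** *For $0<\beta<1/4$ there is $K(\beta)$ such that, with probability tending to one, (1) holds for all fields $h$ and all update orders. For $\|h\|_\infty\le n$, the scan then mixes in $O_\beta(\log n)$ sweeps.*

*Proof.* Put $\delta=(1-4\beta)/2$. The extreme eigenvalues of $J$ converge to $\pm2\beta$. So with probability tending to one, its spectrum lies in an interval of length $1-\delta$.

Let $A,B$ be disjoint with $|A|,|B|\le m<n$. The block $G_{AB}$ has independent entries, so
$$\mathbb P\big(\|G_{AB}\|>2\sqrt m+t\big)\le e^{-t^2/2}.$$
There are at most $(en/m)^{2m}$ such pairs. With $t^2=6m\log(en/m)$, a union bound shows that
$$\|J_{AB}\|\le5\beta\sqrt{\tfrac mn\log\tfrac{en}m}\qquad\text{for all such }A,B,\tag{8}$$
except with probability $(en/m)^{-m}\le1/n$. Thus, with probability tending to one, (8) holds for all $m=2^\ell<n$.

The conditional law of $x_{A\cup B}$ is an Ising model whose matrix is a principal submatrix of $J$. The spectrum of this submatrix lies in the same interval as that of $J$. The same is true of its block-diagonal part with respect to $A,B$, and of all convex combinations of the two.

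By Theorem 2.2(4), Lemma A.1 applies with $\chi=1/\delta$. It gives (H4) with
$$\log c_\ell=\frac{10\beta}\delta\sqrt{\frac{2^\ell}n\log\frac{en}{2^\ell}},\qquad\text{so that}\qquad\sum_\ell\log c_\ell\le\frac{10\beta}\delta\sum_{i\ge0}\sqrt{2^{-i}(1+i)}<\infty.$$
Theorem 3.6(c) completes the proof. ∎

### 4.4 A Gaussian test case

The following example is the slow instance for cyclic coordinate descent studied in [26]. It shows that Theorem 3.6(d) has the right order.

**Proposition 4.5.** *For $n\ge2$ and $\kappa\ge n+1$, there are a Gaussian measure $\pi$ on $\mathbb R^n$ with condition number $\kappa$ and a measure $\mu\neq\pi$ such that*
$$H(\mu P|\pi)\ge\Big(1-\frac{48}{(n-1)\kappa}\Big)H(\mu|\pi).$$

*Proof.* Let $\pi=\mathcal N(0,Q^{-1})$ with $Q=(1-c)I+c\mathbf 1\mathbf 1^\top$. Choose $c\in[\frac12,1)$ such that $\kappa=(1+c(n-1))/(1-c)$. Then $1-c\le n/\kappa$.

Let $\mu=\mathcal N(m,Q^{-1})$. The kernel $P_k$ preserves the covariance and subtracts $z_k$ from the $k$-th coordinate of the mean, where
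$$z_k=(Qm)_k-c\sum_{j<k}z_j.$$
The corresponding step size is $v_k=z_k^2/2$.

Choose $m$ with $(Qm)_k=1+c(k-1)$. Then $z_k=1$ for all $k$, so $\sum_kv_k=n/2$. The component of $Qm$ orthogonal to $\mathbf 1$ has squared norm $c^2n(n^2-1)/12$. Hence
$$H(\mu|\pi)=\tfrac12(Qm)^\top Q^{-1}(Qm)\ge\frac{c^2n(n^2-1)}{24(1-c)}\ge\frac n2\cdot\frac{(n-1)\kappa}{48}.$$
The claim follows from (4). ∎

For $c=\frac12$, this measure satisfies (H1) with $C=2$ by [8], while $K$ is at least of order $n^2$. So (H1) alone does not give a constant independent of $n$. Some control of the interactions, such as (H2) or (H3), is necessary.

## 5 Conclusion

The one-pass argument of [17] carries over from Euclidean projections to the Gibbs sampler once the triangle inequality is replaced by a bound that reflects the interactions. For the hard-core and Ising models, the systematic scan then mixes in $O(\log n)$ sweeps throughout the uniqueness regime, whatever the graph and the order.

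Several questions remain open. Our constant for colorings depends on $\Delta$ and $q$. The result for spin glasses is restricted to $\beta<1/4$. For log-concave targets, the lower bound covers only $\kappa\ge n+1$. We also do not compare the mixing times of the two scans at low temperature, where (H1) fails with a bounded constant.

## Appendix A. Entropy factorization for Ising models

The following lemma is an instance of the localization method of Chen and Eldan [6]; see [27] for block factorizations obtained in this way. We include the proof in the form needed here.

**Lemma A.1.** *Let $\pi=\pi_{J,h}$, let $A_1,\dots,A_r$ be a partition of $V$, and let $M$ consist of the entries of $J$ that join different parts. Suppose that the covariance matrix of $\pi_{J-tM,h'}$ has norm at most $\chi$ for all $t\in[0,1]$ and all $h'$. Then*
$$H(\mu|\pi)\le e^{2\chi\|M\|}\sum_iD_{A_i}(\mu).$$

*Proof.* Let $\Gamma=M+\|M\|I$, so that $0\preceq\Gamma\preceq2\|M\|I$. We observe $Z_t=t\,\Gamma^{1/2}X+W_t$, where $W$ is an independent Brownian motion.

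Let $\mu^t,\pi^t$ be the conditional laws of $X$ given the path of $Z$ up to time $t$, and let $m(\cdot)$ denote the mean. Since $|x|^2=n$ on the cube, Bayes' formula gives
$$\pi^t=\pi_{J-tM,\;h+\Gamma^{1/2}Z_t}.$$

Put $u(t)=\mathbb E_\mu H(\mu^t|\pi^t)$. By the chain rule, $u(0)-u(t)$ is the relative entropy between the two laws of $(Z_s)_{s\le t}$. In its own filtration, $Z$ is a Brownian motion with bounded drift $\Gamma^{1/2}m(\mu^s)$ or $\Gamma^{1/2}m(\pi^s)$, respectively. Girsanov's theorem gives
$$u(0)-u(t)=\frac12\int_0^t\mathbb E_\mu\big|\Gamma^{1/2}\big(m(\mu^s)-m(\pi^s)\big)\big|^2\,ds.$$

The covariance bound holds for all fields, so the logarithmic Laplace transform of $\pi^s$ has Hessian at most $\chi I$. By (3),
$$|m(\mu^s)-m(\pi^s)|^2\le2\chi H(\mu^s|\pi^s).$$
Hence $u'\ge-2\chi\|M\|u$ almost everywhere, and $H(\mu|\pi)=u(0)\le e^{2\chi\|M\|}u(1)$.

The measure $\pi^1$ is a product over the partition. Therefore $H(\mu^1|\pi^1)\le\sum_iD^{\pi^1}_{A_i}(\mu^1)$. Taking expectations and applying Lemma 2.1 proves the claim. ∎

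## Appendix B. Metric calmness of the hard-core model

Two-block inequalities are classical under two-sided bounds on a density [28]. Hard constraints require a version that uses only an upper bound.

**Lemma B.1.** *Let $\nu$ be the law of a pair $(X,Y)$ with finitely many values. Suppose that $\nu\le(1+\varepsilon)\,\nu_X\otimes\nu_Y$ for some $\varepsilon\in(0,1)$. Then*
$$(1-\varepsilon)H(\mu|\nu)\le D^\nu_X(\mu)+D^\nu_Y(\mu).$$

*Proof.* Write $\nu=(1+\varepsilon)\nu_X\otimes\nu_Y-\varepsilon\tau$. Then $\tau$ is a probability measure with the same marginals as $\nu$.

Let $g=g(X)\ge0$ have mean $1$, and put $z=1-\mathbb E_\tau[g|Y]$. Then $\mathbb Ez=0$ and $\mathbb E_\nu[g|Y]=1+\varepsilon z$, so $-1/\varepsilon\le z\le1$. On this interval,
$$(1+\varepsilon z)^{1+1/\varepsilon}-1-(1+\varepsilon)z\le\frac1\varepsilon\Big((1-z)^{1+\varepsilon}-1+(1+\varepsilon)z\Big).$$
Indeed, both sides vanish at $0$ together with their first derivatives. Their second derivatives are $(1+\varepsilon)(1+\varepsilon z)^{(1-\varepsilon)/\varepsilon}$ and $(1+\varepsilon)(1-z)^{-(1-\varepsilon)}$. These are ordered correctly because $(1+\varepsilon z)^{1/\varepsilon}\le e^z\le(1-z)^{-1}$.

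Taking expectations and using the inequalities of Bernoulli and Jensen, we find
$$\mathbb E(1+\varepsilon z)^{1+1/\varepsilon}\le1+\frac{\mathbb E(1-z)^{1+\varepsilon}-1}\varepsilon\le\big(\mathbb E(1-z)^{1+\varepsilon}\big)^{1/\varepsilon}\le\big(\mathbb Eg^{1+\varepsilon}\big)^{1/\varepsilon}.$$
By homogeneity and Hölder's inequality,
$$\mathbb E_\nu[g(X)\tilde g(Y)]\le\|g\|_{1+\varepsilon}\|\tilde g\|_{1+\varepsilon}\qquad\text{for all }g,\tilde g\ge0.$$

Choose $g=(d\mu_X/d\nu_X)^{1/(1+\varepsilon)}$ and $\tilde g=(d\mu_Y/d\nu_Y)^{1/(1+\varepsilon)}$. The variational inequality with $\varphi=\log(g\tilde g)$ gives
$$H(\mu_X|\nu_X)+H(\mu_Y|\nu_Y)\le(1+\varepsilon)H(\mu|\nu).$$
By the chain rule, the left side equals $2H(\mu|\nu)-D^\nu_X(\mu)-D^\nu_Y(\mu)$. ∎

**Lemma B.2.** *The hard-core model on a graph of maximum degree at most $\Delta$ satisfies (H3) with $a=\Delta\lambda$.*

*Proof.* Condition on all sites except $j$ and $k$. The resulting law is a product unless $j$ and $k$ are adjacent and neither has an occupied neighbor among the other sites.

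In that case the states $00,10,01$ have weights $1,\lambda,\lambda$. The density with respect to the product of the marginals is at most $(1+2\lambda)/(1+\lambda)$. By Lemma B.1, we may take $\rho_{jk}=\lambda/(1+\lambda)$ on edges and $\rho_{jk}=0$ otherwise. Each edge then contributes $\log(1+\lambda)\le\lambda$ to the sum in (H3). ∎

**Proposition B.3.** *For $\lambda\le(1-\delta)\lambda_c(\Delta)$, the hard-core model satisfies (H1) with $C$ depending only on $\delta$.*

*Proof.* Write $\Phi=\sum_jD_j$.

**Step 1.** We first treat any hard-core model with $\Delta\lambda\le\frac1{10}$. By Lemma B.2 we may take $a=\frac1{10}$, so $e^a\le1.11$ and $ae^a\le\frac19$.

Use (5) with $l=0$ and $m=j-1$, and sum over $j$. This gives
$$\sum_kv_k\le e^a\Phi(\mu)+ae^a\sum_kv_k,\qquad\text{hence}\qquad\sum_kv_k\le\tfrac54\Phi(\mu).$$
By (6), it follows that $\Phi(\mu P)\le\frac17\Phi(\mu)$.

The scan is irreducible and aperiodic, since one sweep can lead from any independent set to the empty set and from the empty set to any independent set. Thus $H(\mu P^t|\pi)\to0$. Summing (4) over all sweeps yields
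$$H(\mu|\pi)\le\tfrac54\sum_{t\ge0}7^{-t}\,\Phi(\mu)\le\tfrac32\Phi(\mu).$$

**Step 2.** Now let $\lambda\le(1-\delta)\lambda_c(\Delta)$, so that $\Delta\lambda\le12$. Take $Z$ as in Theorem 2.2(2), with $\theta=\frac1{120}$.

Under $\pi^Z$, the vertices of $Z$ are occupied and their neighbors are empty. The remaining sites form a hard-core model with fugacity $\theta\lambda$, to which Step 1 applies. Theorem 2.2(2), Step 1 and Lemma 2.1 give
$$H(\mu|\pi)\le C_{\delta,\theta}\,\mathbb E_\mu H(\mu^Z|\pi^Z)\le\tfrac32C_{\delta,\theta}\sum_j\mathbb E_\mu D_j^{\pi^Z}(\mu^Z)\le\tfrac32C_{\delta,\theta}\,\Phi(\mu).\qquad∎$$
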